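\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\wh}{\widehat}
\newcommand{\leak}{\mathrm{leak}}

\title{Implicit Moment Estimation and Learning\\ Observable Hidden Markov Models and POMDPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of learning a sequential model with a hidden state, assuming only that the model is \emph{observable}: state distributions at distance $\Delta$ produce observations at distance at least $\gamma\Delta$. The known polynomial-time algorithms also require well-conditioned transitions. We remove this requirement. Our method resembles the implicit moment tensor estimation of Diakonikolas and Kane, which compresses a high-order tensor one order at a time and whose error can grow exponentially with the order. We give an algorithm for sequential models in which the error does not compound. It has two consequences for models with horizon $H$, $d$ observations and $b$ actions.
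\begin{itemize}
\item \textbf{Hidden Markov Models.} Every $\gamma$-observable HMM, with arbitrary and time-varying transitions, can be learned from i.i.d.\ trajectories to total variation distance $\eps$ in time $\poly(d,H,1/\gamma,1/\eps)$. For overcomplete HMMs that are observable from $m$ consecutive symbols, $d$ is replaced by $d^m$. The best previous bound was quasi-polynomial for constant $\gamma$ and exponential in $1/\gamma$.
\item \textbf{Partially Observable Markov Decision Processes.} A near-optimal policy for a $\gamma$-observable POMDP can be learned from polynomially many episodes in time $(db)^{O(\gamma^{-4}\log(dH/(\gamma\eps)))}$. Previous algorithms either used quasi-polynomially many episodes or had no subexponential time bound. Quasi-polynomial time is necessary under the Exponential Time Hypothesis.
\end{itemize}
\end{abstract}

\section{Introduction}

Hidden Markov models (HMMs) go back to Baum and Petrie~\cite{BP66}. Together with their controlled counterparts, the partially observable Markov decision processes (POMDPs), they are the basic models of sequential data with a latent state. We are interested in learning such a model from sampled trajectories, in time polynomial in its size. Some assumption is needed, since HMMs can encode noisy parities~\cite{MR06}.

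For two decades, the standard way around this barrier has been to assume that both the emission matrix and the transition matrix are well conditioned~\cite{MR06,HKZ12,AHK12}. The first assumption, called observability, says that the observations carry information about the state. The second is harder to justify. It fails as soon as two states have nearly the same successor distribution, and it is not needed for polynomial sample complexity~\cite{JKKL20}. This leaves a basic question.
\begin{quote}
\emph{Does observability alone suffice to learn an HMM in polynomial time?}
\end{quote}
We show that it does. The same technique gives a learner for observable POMDPs with polynomial sample complexity and quasi-polynomial running time. We state these results first, and then the general algorithm behind them.

\subsection{Efficiently Learning Observable Models}

\paragraph{Hidden Markov Models}
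An HMM of length $H$ consists of a Markov chain $S_1,\dots,S_H$ on $[k]$ and observations $o_t\in[d]$, where $o_t$ is drawn from column $S_t$ of an emission matrix $O_t$. Transitions and emissions are unknown and may depend on $t$. The HMM is \emph{$\gamma$-observable} if $\|O_tv\|_1\ge\gamma\|v\|_1$ for all $t$ and all $v\in\R^k$.\footnote{Some papers require this only when the entries of $v$ sum to zero. The two definitions agree up to a factor of $3$ in $\gamma$.} It is \emph{$(m,\gamma)$-observable} if the same holds for windows of $m$ consecutive observations (Definition~\ref{def:multi}), which allows $k$ to be much larger than $d$.

Under observability alone, the best known algorithm estimates the law of the next symbol given each sufficiently long recent window. By the filter stability theorem of Golowich, Moitra and Rohatgi~\cite{GMR23}, this takes time $d^{\poly(1/\gamma)\log(dH/\eps)}$ for $m=1$. See also the discussion in~\cite[Section 1.3]{LM25}. We prove the following (see Theorem~\ref{thm:hmm}).

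\begin{theorem}[Learning Observable HMMs]\label{thm:hmm-inf}
There is an algorithm that, given i.i.d.\ trajectories of an $(m,\gamma)$-observable HMM, runs in time $\poly(d^m,H,1/\gamma,1/\eps)$ and with high probability outputs a distribution within total variation distance $\eps$ of the law of the trajectory. The hypothesis can be sampled and evaluated in polynomial time.
\end{theorem}

Nothing is assumed about the transitions, the initial distribution, or mixing. The learner is improper: its hypothesis is a next-symbol predictor, and need not be an HMM.

\begin{remark}
The dependence on $m$ and $\gamma$ cannot be replaced by $\poly(m,\log(1/\gamma))$ unless noisy parity is easy. Every HMM of length $m$ is $(m,1)$-observable, including the parity construction of~\cite{MR06}. That construction also becomes $\gamma$-observable if each state announces its name with probability $\gamma$. For $\gamma=2^{-H}$, polynomially many samples do not see this change.
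\end{remark}

\paragraph{Partially Observable Markov Decision Processes}
In a POMDP, the learner plays an action $a_t\in[b]$ after each observation, and the transition depends on that action. Observable POMDPs can be learned from polynomially many episodes~\cite{JKKL20,LCSJ22,CBM23}, but these algorithms optimize over a confidence set of models, for which no subexponential implementation is known. Golowich, Moitra and Rohatgi~\cite{GMR22} achieved quasi-polynomial time, at the price of quasi-polynomially many episodes. To our knowledge, the two guarantees had been combined only for learners that see the hidden state during training~\cite{CLOZ24}. We combine them in the standard model (see Theorem~\ref{thm:pomdp}).

\begin{theorem}[Learning Observable POMDPs]\label{thm:pomdp-inf}
There is an algorithm that interacts with a $\gamma$-observable POMDP for $\poly(d,b,H,1/\gamma,1/\eps)$ episodes, runs in time $(db)^{O(\gamma^{-4}\log(dH/(\gamma\eps)))}$, and with high probability outputs an $\eps$-optimal policy.
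\end{theorem}

Under the Exponential Time Hypothesis, quasi-polynomial time is needed even when the POMDP is given as input~\cite{GMR23}. Our algorithm in fact learns a model that is accurate under every policy, so the rewards may be revealed afterwards.

\subsection{Main Result: Implicit Moment Estimation for Stable Processes}

Let $\Sigma=[d]\times[b]$, and suppose that after $t$ steps we can read a bounded random vector $Y_t$ that includes the next observation. The joint moments of the history and $Y_t$ form a tensor $M_t$ of order $t+1$, with one vector $M_t(x)$ for each history $x\in\Sigma^t$. In an observable model these tensors obey a linear recursion
\[
M_t(xz)=A_{t,z}M_{t-1}(x),
\]
where $A_{t,z}$ are the observable operators of~\cite{Jae00,HKZ12}. We call the process \emph{stable} if products of these operators have polynomially bounded total norm. The formal version of the next statement is Proposition~\ref{prop:main}.

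\begin{proposition}[Informal]\label{prop:inf}
For a stable process of horizon $n$, polynomially many episodes suffice to compute a polynomial-size model that is $\eps$-accurate under every policy. The running time is polynomial if there is one action, and $(db)^n$ times a polynomial in general.
\end{proposition}

\paragraph{Comparison to Prior Work}
Our method resembles the implicit moment estimation of Diakonikolas and Kane~\cite{DK24}, which generalizes work of Liu and Li~\cite{LL22}. Their algorithm handles tensors $\sum_iw_iv_i^{\otimes t}$ with $w_i\ge0$ without ever writing them down. At each order it keeps a small family of succinctly described test tensors. It reaches the next order by tensoring the family with $\R^d$, measuring the result from samples, and projecting away the small singular directions. We also keep a small family of tests at each order and tensor them with a symbol. However, their error bound contains the factor $(1+\max_i\|v_i\|)^t$. This is affordable at logarithmic order, whereas our tensors have order as large as the horizon. Our contribution is a way to perform the projections, and to choose the tests, that avoids any such factor.

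\subsection{Technical Overview}

\subsubsection{Proof Overview of Proposition~\ref{prop:inf}}

For any efficiently computable test $g:\Sigma^t\to[-1,1]$ we can estimate the vector $f=\sum_xg(x)M_t(x)$. Tensoring $g$ with a symbol $z$ gives an estimate of $A_{t+1,z}f$. A family of tests therefore determines the operators on the directions in which its vectors are large. We record the remaining uncertainty in a matrix $W_t$, such that the error of our operator on a vector $v$ is at most a polynomial times $\|W_tv\|$.

\paragraph{Compounding Errors}
If the transitions are ill conditioned, the vectors $f$ can have singular values at every scale. When we multiply the estimated operators along a history, small errors drift into directions where the estimates are poor. One would like to project back after each step, as in~\cite{DK24}. But projections are non-expansive in the Euclidean norm, while the true operators are non-expansive in an $\ell_1$ norm whose basis we do not know. Alternating the two may lose a constant factor at every step.

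We instead impose all the projections at once. Given a history, we solve one least-squares problem for a whole sequence of vectors $q_0,\dots,q_t$ that nearly obeys the estimated recursion and keeps every $W_jq_j$ small. If the residual is small, this sequence nearly obeys the \emph{true} recursion. Its errors then propagate only through the true operators, which are stable.

\paragraph{Finding the Tests}
If the residual is large, we need a test that reveals a new direction. The normal equations provide one. They express the norm of the residual as a linear function of the unknown tensors $M_j$, with coefficients read off from the normalized residual. After averaging over histories drawn from our own model, each coordinate of the normalized residual becomes a bounded test. A large average residual forces one of these tests to have a vector outside the explored directions. This argument is an exact identity, and does not require the current model to be accurate. We add the test and repeat. A determinant bounds the number of repetitions.

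\subsubsection{From Proposition~\ref{prop:inf} to Learning Observable Models}

For HMMs it suffices to check stability. For POMDPs, the horizon is too long to apply the proposition directly. By filter stability, however, the next observation is well predicted by the last $L=O(\gamma^{-4}\log(dH/(\gamma\eps)))$ steps. We apply the proposition to each window of this length, which takes quasi-polynomial time but only polynomially many episodes. Each window must start from a state distribution that covers the reachable states. As in~\cite{GMR22}, we obtain it by computing a spanning set of policies in the current model, and we count the states that have become easy to reach, in the manner of~\cite{KS02}.

\subsection{Prior and Related Work}

\paragraph{Learning HMMs}
The algorithms of~\cite{MR06,HKZ12,AHK12} depend polynomially on the inverse of the least singular value of the transition matrix, or of a related moment matrix. Transitions of reduced rank were treated in~\cite{SBG10}, with a dependence on the least nonzero singular value. Kulesza, Rao and Singh~\cite{KRS14} showed that discarding even very small singular values can make spectral learning fail badly. The algorithms for overcomplete HMMs in~\cite{SKLV17,BCPV19} assume sparse, well-conditioned transitions and random or smoothed emissions. Short windows predict any HMM well on average over time~\cite{SKLV18}, which is weaker than learning in total variation.

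With conditional queries, every HMM is learnable in polynomial time~\cite{KKMZ23,LM25}. Liu and Moitra~\cite{LM25} also face compounding errors. They control them by projecting in relative entropy, using conditional laws obtained from the queries. Closest to our least-squares step is the algorithm of Golowich, Liu and Shetty~\cite{GLS25} for models of low logit rank. It chooses the coefficients for a sequence by a linear program and grows its basis by an elliptical potential argument, using logit queries. Our HMM learner sees only random trajectories, and the residual tests take the place of queries. The least-squares problem itself has the form of a Kalman smoother~\cite{Kal60}.

\paragraph{Learning POMDPs}
Early spectral methods assumed full-rank transitions~\cite{ALA16}. The sample-efficient algorithms of~\cite{JKKL20,LCSJ22,CBM23} do not, and our notion of stability is close to the B-stability of~\cite{CBM23}. Lemma~\ref{lem:filter} is a form of the filter stability theorem of~\cite{GMR23}, with the same exponent $\gamma^{-4}$. We include a short proof of the form that we need.

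\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:main} proves Proposition~\ref{prop:inf}, and Section~\ref{sec:apps} derives the two learning theorems from it.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation}
We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix, $e_i$ for a standard basis vector, and $O^+$ for the pseudoinverse of $O$. Absolute values and positive parts of vectors are taken entrywise. We assume $d\ge2$. Running times count operations on real numbers, and we treat standard linear algebra as exact.

\paragraph{Controlled Processes}
In step $t$ of a \emph{process} of horizon $n$, the process emits $o_t\in[d]$ and the learner then plays $a_t\in[b]$. We write $x_t=(o_t,a_t)\in\Sigma=[d]\times[b]$ and call $x\in\Sigma^t$ a \emph{history}. A process $P$ is specified by the laws $P(\cdot\mid x)$ of the next observation, and a \emph{policy} $\pi$ by the laws $\pi(\cdot\mid x,o)$ of the next action. Put
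\[
P(x)=\prod_jP(o_j\mid x_{<j}),\qquad \pi(x)=\prod_j\pi(a_j\mid x_{<j},o_j),\qquad P^\pi(x)=\pi(x)P(x).
\]
Thus $P^\pi$ is the law of the history under $\pi$. We write $\pi(y\mid x)$ for the product of those factors of $\pi(xy)$ that belong to $y$. When $b=1$ there is only one policy.

\begin{fact}\label{fact:hybrid}
For processes $P,Q$ and any policy $\pi$,
\[
\dtv(P^\pi,Q^\pi)\le\sum_{t<n}\sum_{x\in\Sigma^t}\pi(x)\min\{P(x),Q(x)\}\;\dtv\big(P(\cdot\mid x),Q(\cdot\mid x)\big).
\]
\end{fact}
\begin{proof}
Couple the two processes optimally at each step, with equal actions as long as the histories agree. The term for $x$ bounds the probability that they first disagree immediately after $x$.
\end{proof}

We also use the elliptical potential argument (see, e.g.,~\cite{APS11}). For $0<\lambda\le1/2$, let $N(D,\lambda)=O(D\log(D/\lambda))$ be the largest integer $N$ with $2^N\le(1+N/\lambda)^D$.

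\begin{fact}\label{fact:potential}
Let $f_1,\dots,f_N\in[-1,1]^D$ and $C_i=\lambda I+\sum_{j\le i}f_jf_j^\top$. If $f_i^\top C_{i-1}^{-1}f_i>1$ for every $i$, then $N\le N(D,\lambda)$.
\end{fact}
\begin{proof}
Each step at least doubles the determinant, and $\det C_N\le(\mathrm{tr}\,C_N/D)^D\le(\lambda+N)^D$.
\end{proof}

\section{Main Result: Proof of Proposition~\ref{prop:inf}}\label{sec:main}

\subsection{Formal Framework and Statement of Main Result}

\begin{definition}[Probe]
A process $P$ of horizon $n$ has a \emph{probe} of dimension $D$ if, after any history $x$ of length $t\le n-1$, the learner may end the episode by reading a random vector $Y_t\in[-1,1]^D$. The law of $Y_t$ depends only on $x$, and its first $d$ coordinates are the indicator vector of $o_{t+1}$. The \emph{moment tensors} are $M_t(x)=P(x)\,\E[Y_t\mid x]$.
\end{definition}

In particular, the first $d$ coordinates of $M_t(x)$ are $P(x)P(\cdot\mid x)$. We regard $M_0$ as a vector in $\R^D$.

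\begin{definition}[Stability]\label{def:stable}
The probe is \emph{$\kappa$-stable} if there are $D\times D$ matrices $A_{t,z}$, for $1\le t\le n-1$ and $z\in\Sigma$, such that:
\begin{enumerate}
\item $M_t(xz)=A_{t,z}M_{t-1}(x)$ for all $x\in\Sigma^{t-1}$.
\item For all $0\le j\le t\le n-1$, all $x\in\Sigma^j$ and all policies $\pi$,
\[
\sum_{y=y_{j+1}\cdots y_t}\pi(y\mid x)\,\|A_y\|\le\kappa,\qquad\text{where }A_y=A_{t,y_t}\cdots A_{j+1,y_{j+1}}.
\]
\end{enumerate}
\end{definition}

The empty product gives $\kappa\ge1$. A policy that plays the action of $z$ gives $\|A_{t,z}\|\le\kappa$.

\begin{proposition}[Implicit Moment Estimation for Stable Processes]\label{prop:main}
Let $P$ be a process of horizon $n$ with a $\kappa$-stable probe of dimension $D$. There is an algorithm that, given $\kappa$ and $\eps,\tau\in(0,1)$, uses $\poly(d,b,D,n,\kappa,1/\eps,\log(1/\tau))$ episodes and outputs a process $Q$ such that, with probability at least $1-\tau$,
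\[
\dtv(P^\pi,Q^\pi)\le\eps\qquad\text{for every policy }\pi.
\]
Each law $Q(\cdot\mid x)$ can be computed in polynomial time. The algorithm runs in polynomial time if $b=1$, and in $(db)^n$ times polynomial time in general.
\end{proposition}

Throughout this section we use the parameters
\begin{equation}\label{eq:params}
\eta=\frac{\eps}{2n},\qquad \sqrt\lambda=\frac{\eta^3}{72\kappa^3n^2d^3bD},\qquad \Delta=9\kappa ndbD\sqrt\lambda=\frac{\eta^3}{8\kappa^2nd^2}.
\end{equation}

\subsection{Sketches and their Properties}

\begin{definition}[Tests]
A \emph{test} of level $t$ is a pair $(\pi,g)$, where $\pi$ is a policy and $g(x)$, for $x\in\Sigma^t$, is the mean of a randomized procedure with outputs in $[-1,1]$. Its \emph{moment vector} is
\[
f(\pi,g)=\sum_{x\in\Sigma^t}\pi(x)g(x)M_t(x).
\]
For $t\le n-2$ and $z\in\Sigma$, its \emph{lift} by $z$ is $\sum_x\pi(x)g(x)M_{t+1}(xz)=A_{t+1,z}f(\pi,g)$.
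\end{definition}

One episode gives an unbiased estimate in $[-1,1]^D$ of either vector. For the moment vector, follow $\pi$ for $t$ steps and multiply $Y_t$ by the output of the procedure. For the lift by $z=(o,a)$, continue with action $a$, and multiply $\mathbf 1\{o_{t+1}=o\}Y_{t+1}$ by that output.

\begin{definition}[Sketch]
A \emph{sketch} consists of a vector $\wh M_0\in\R^D$ and, for each $0\le t\le n-2$, matrices $\wh F_t$ and $\wh F_{t,z}$, $z\in\Sigma$, with $D$ rows and a common number of columns. It defines
\[
C_t=\lambda I+\wh F_t\wh F_t^\top,\qquad W_t=\sqrt\lambda\,C_t^{-1/2},\qquad \wh A_{t+1,z}=\wh F_{t,z}\wh F_t^\top C_t^{-1}.
\]
It is \emph{accurate} if $\|\wh M_0-M_0\|\le\sqrt\lambda$ and there are matrices $F_t$ with $\|\wh F_t-F_t\|\le\sqrt\lambda$ and $\|\wh F_{t,z}-A_{t+1,z}F_t\|\le\sqrt\lambda$ for all $t,z$.
\end{definition}

The columns will be estimates of moment vectors and of their lifts. Note that $\|W_t\|\le1$. One can think of $W_t$ as a soft projection onto the directions that the tests have not explored.

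\begin{lemma}[Operator Error]\label{lem:operator}
For an accurate sketch and every $v\in\R^D$, we have $\|(\wh A_{t+1,z}-A_{t+1,z})v\|\le3\kappa\|W_tv\|$.
\end{lemma}
\begin{proof}
Dropping the time indices and writing $A=A_{t+1,z}$, we have
\[
\wh A-A=(\wh F_z-A\wh F)\wh F^\top C^{-1}-\lambda AC^{-1}.
\]
Accuracy gives $\|\wh F_z-A\wh F\|\le(1+\kappa)\sqrt\lambda$. Also $\|\wh F^\top C^{-1}v\|\le\|C^{-1/2}v\|=\|Wv\|/\sqrt\lambda$ and $\|\lambda C^{-1}v\|=\|W^2v\|\le\|Wv\|$. The error is thus at most $(1+2\kappa)\|Wv\|$.
\end{proof}

\paragraph{The Model of a Sketch}
We define a process $Q$ by induction on the length of the history. Let $x\in\Sigma^t$ with $t\le n-1$. The numbers $\ell_j=Q(o_j\mid x_{<j})$, $j\le t$, are already defined. For $q=(q_0,\dots,q_t)\in(\R^D)^{t+1}$, consider the residual
\begin{equation}\label{eq:rho}
\rho_x(q)=\Big(q_0-\wh M_0,\ \ \big(q_j-\ell_j^{-1}\wh A_{j,x_j}q_{j-1}\big)_{j=1}^t,\ \ \big(W_{j-1}q_{j-1}\big)_{j=1}^t\Big).
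\end{equation}
Let $q^x$ minimize $\|\rho_x(q)\|$. The minimizer is unique, because the first $t+1$ blocks of $\rho_x(q)$ determine $q$. Put
\[
R(x)=\|\rho_x(q^x)\|,\qquad u(x)=\rho_x(q^x)/R(x),
\]
with $u(x)=0$ if $R(x)=0$. Denote the blocks of $u$ by $u_0$, $(u_j)_{j=1}^t$ and $(u'_j)_{j=1}^t$, in the order of~\eqref{eq:rho}. Let $\wh y(x)$ consist of the first $d$ coordinates of $q^x_t$. Let $\bar y(x)=\wh y(x)_+/\|\wh y(x)_+\|_1$, or the uniform distribution if $\wh y(x)_+=0$. Finally, set
\[
Q(o\mid x)=(1-\eta)\,\bar y(x)_o+\eta/d.
\]
Computing $Q(\cdot\mid x)$, $R(x)$ and $u(x)$ takes at most $n$ least-squares problems in at most $nD$ unknowns. Note that $\ell_j\ge\eta/d$ always holds.

\begin{definition}[Residual Tests]
Fix a policy $\pi$ and $1\le t\le n-1$. For $j\in[t]$, $i\in[D]$ and $z=(o,a)\in\Sigma$, define functions of $x\in\Sigma^{j-1}$ by
\[
g_{j,z,i}(x)=\pi(a\mid x,o)\;\E\big[u_j(X)_i\ \big|\ X_{\le j}=xz\big],\qquad g'_{j,i}(x)=\E\big[u'_j(X)_i\ \big|\ X_{<j}=x\big].
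\]
Here $X$ is obtained by extending the given prefix to length $t$ under $Q$ and $\pi$. The pairs $(\pi,g_{j,z,i})$ and $(\pi,g'_{j,i})$ are the \emph{residual tests} of $(\pi,t)$. They have level $j-1$.
\end{definition}

Since $\|u\|\le1$, these are indeed tests. Each is evaluated by one simulation of $Q$, which uses no data.

\subsection{Algorithm and Analysis}

Let $N=N(D,\lambda)$. Every estimate below is an average over fresh episodes, with target Euclidean error $\sqrt{\lambda/N}$.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Algorithm} \texttt{Stable-Moment-Estimation}
\begin{enumerate}
\item Let $\wh M_0$ be an estimate of $M_0$. Start with matrices $\wh F_t,\wh F_{t,z}$ that have no columns.
\item Repeat:
\begin{enumerate}
\item Let $Q$ be the model of the current sketch.
\item For each $1\le t\le n-1$, find a policy $\pi_t$ that maximizes the expectation of $R(X)$ over histories $X\sim Q^{\pi_t}$ of length $t$.
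\item Estimate the moment vector of every residual test of every pair $(\pi_t,t)$.
\item If some test of level $j$ has an estimate $\wh f$ with $\|W_j\wh f\|>\sqrt\lambda$, choose one such test. Append $\wh f$ to $\wh F_j$, and for each $z$ append an estimate of its lift to $\wh F_{j,z}$.
\item If there is no such test, return $Q$.
\end{enumerate}
\end{enumerate}}}
\medskip

The analysis compares $q^x$ with the true moments, rescaled by the model:
\begin{equation}\label{eq:p}
p_j(x)=\frac{M_j(x_{\le j})}{Q(x_{\le j})},\qquad\text{so that}\qquad p_0=M_0,\quad p_j=\ell_j^{-1}A_{j,x_j}p_{j-1}.
\end{equation}

\begin{lemma}[Explored Tests Imply Small Residuals]\label{lem:dual}
Suppose that the sketch is accurate and that every residual test of $(\pi,t)$ satisfies $\|W_jf\|\le2\sqrt\lambda$, where $j$ is its level and $f$ its moment vector. Then $\E[R(X)]\le\Delta$ for $X\sim Q^\pi$ of length $t$.
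\end{lemma}
\begin{proof}
The map $\rho_x$ is affine and $q^x$ minimizes its norm. Hence $\rho_x(q^x)$ is orthogonal to $\rho_x(p)-\rho_x(q^x)$, which gives $R(x)=\langle u(x),\rho_x(p)\rangle$. By~\eqref{eq:p},
\begin{equation}\label{eq:dual}
R(x)=\langle u_0,M_0-\wh M_0\rangle+\sum_{j=1}^t\ell_j^{-1}\big\langle u_j,(A_{j,x_j}-\wh A_{j,x_j})p_{j-1}\big\rangle+\sum_{j=1}^t\langle u'_j,W_{j-1}p_{j-1}\rangle .
\end{equation}
We take the expectation of each term under $Q^\pi$. The prefix $x_{<j}$ has probability $\pi(x_{<j})Q(x_{<j})$, and the factor $Q(x_{<j})$ cancels the denominator of $p_{j-1}$. Therefore
\[
\E\langle u'_j,W_{j-1}p_{j-1}\rangle=\sum_{i=1}^D\big\langle e_i,W_{j-1}f(\pi,g'_{j,i})\big\rangle\le2D\sqrt\lambda .
\]
Given that prefix, the next symbol is $z=(o,a)$ with probability $\ell_j\,\pi(a\mid x_{<j},o)$, and this factor $\ell_j$ cancels $\ell_j^{-1}$. By Lemma~\ref{lem:operator},
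\[
\E\Big[\ell_j^{-1}\big\langle u_j,(A_{j,X_j}-\wh A_{j,X_j})p_{j-1}\big\rangle\Big]=\sum_{z\in\Sigma}\sum_{i=1}^D\big\langle e_i,(A_{j,z}-\wh A_{j,z})f(\pi,g_{j,z,i})\big\rangle\le6\kappa dbD\sqrt\lambda .
\]
The first term of~\eqref{eq:dual} is at most $\sqrt\lambda$. In total, $\E[R(X)]\le(1+8\kappa ndbD)\sqrt\lambda\le\Delta$.
\end{proof}

\begin{lemma}[Small Residuals Imply an Accurate Model]\label{lem:sound}
Suppose that the sketch is accurate. Let $\pi$ be a policy with $\E[R(X)]\le\Delta$ for $X\sim Q^\pi$ of each length $t\le n-1$. Then $\dtv(P^\pi,Q^\pi)\le\eps$.
\end{lemma}
\begin{proof}
Fix $x\in\Sigma^t$ and write $q=q^x$. The violations of the \emph{true} recursion are
\[
r_0=q_0-M_0,\qquad r_j=q_j-\ell_j^{-1}A_{j,x_j}q_{j-1}.
\]
Every block of $\rho_x(q)$ has norm at most $R(x)$. Hence $\|r_0\|\le R(x)+\sqrt\lambda$, and Lemma~\ref{lem:operator} gives $\|r_j\|\le R(x)+(d/\eta)\,3\kappa R(x)$ for $j\ge1$. So all these norms are at most
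\[
\zeta(x)=(4\kappa d/\eta)\big(R(x)+\sqrt\lambda\big).
\]
Subtracting~\eqref{eq:p} and unrolling the recursion, we get
\[
q_t-p_t=\sum_{j=0}^t\frac{A_{x_{j+1}\cdots x_t}\,r_j}{\ell_{j+1}\cdots\ell_t},\qquad\text{so}\qquad\|q_t-p_t\|\le\zeta(x)\Lambda(x),\quad \Lambda(x)=\sum_{j=0}^t\frac{\|A_{x_{j+1}\cdots x_t}\|}{\ell_{j+1}\cdots\ell_t}.
\]
Under $Q^\pi$, the conditional expectation of the $j$th term of $\Lambda$ given $x_{\le j}$ is $\sum_y\pi(y\mid x_{\le j})\|A_y\|\le\kappa$. Thus $\E[\Lambda]\le n\kappa$. Also $\E[\zeta]\le8\kappa d\Delta/\eta$.

Let $y(x)$ consist of the first $d$ coordinates of $p_t$. Then $\|\wh y-y\|_1\le\sqrt d\,\zeta\Lambda$. Using $\min\{1,s\}\le\sqrt s$, Cauchy--Schwarz and~\eqref{eq:params}, we obtain
\begin{equation}\label{eq:yerr}
\E\big[\min\{1,\|\wh y-y\|_1\}\big]\le\big(\sqrt d\;\E[\zeta]\,\E[\Lambda]\big)^{1/2}\le\big(8\kappa^2nd^{3/2}\Delta/\eta\big)^{1/2}\le\eta .
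\end{equation}

It remains to account for the normalization. We have $y=\omega P(\cdot\mid x)$ with $\omega=P(x)/Q(x)$. Since $y\ge0$ and $\|y\|_1=\omega$,
\[
\omega\,\|P(\cdot\mid x)-\bar y\|_1\le\|y-\wh y_+\|_1+\big|\,\|\wh y_+\|_1-\omega\,\big|\le2\|y-\wh y_+\|_1\le2\|y-\wh y\|_1 .
\]
It follows that
\[
\min\{1,\omega\}\;\dtv\big(P(\cdot\mid x),Q(\cdot\mid x)\big)\le\eta+\min\{1,\|\wh y-y\|_1\}.
\]
By~\eqref{eq:yerr}, each length $t$ contributes at most $2\eta$ to the sum in Fact~\ref{fact:hybrid}. The total is at most $2n\eta=\eps$.
\end{proof}

\paragraph{Proof of Proposition~\ref{prop:main}}
All estimates lie in $[-1,1]^D$, and the condition in Step 2(d) says that $\wh f^\top C_j^{-1}\wh f>1$. By Fact~\ref{fact:potential}, each level receives at most $N$ columns, so the loop runs at most $nN+1$ times. Each iteration makes $O(n^2dbD)$ estimates. By Hoeffding's inequality and a union bound, polynomially many episodes ensure that, with probability $1-\tau$, every estimate has error at most $\sqrt{\lambda/N}$. Assume that this happens.

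Each matrix in the sketch has at most $N$ columns, so the sketch is always accurate. When the algorithm stops, every residual test of every $(\pi_t,t)$ has $\|W_jf\|\le\|W_j\wh f\|+\|f-\wh f\|\le2\sqrt\lambda$. By Lemma~\ref{lem:dual}, the expected residual at length $t$ is at most $\Delta$ under $\pi_t$. By the choice of $\pi_t$, the same holds under every policy. For $t=0$ the residual is zero. Lemma~\ref{lem:sound} now gives the claimed accuracy.

If $b=1$, there is nothing to do in Step 2(b). Otherwise we perform it by backward induction on the tree of histories, which has $O((db)^n)$ nodes, and we store the policies as tables. All other steps take polynomial time. \qed

\section{Learning Theory Applications}\label{sec:apps}

\subsection{Technical Machinery}

A POMDP of horizon $H$ has states $[k]$, an initial distribution $\mu$, and column-stochastic matrices $O_t\in\R^{d\times k}$ and $T_{t,a}\in\R^{k\times k}$. At step $t$, the observation $o_t$ is drawn from column $S_t$ of $O_t$, and $S_{t+1}$ is drawn from column $S_t$ of $T_{t,a_t}$. An HMM is the case $b=1$. Let $D_{t,o}$ be the diagonal matrix formed from row $o$ of $O_t$, and put $G_{t,(o,a)}=T_{t,a}D_{t,o}$. We write $G_y$ for the product of these matrices along a string $y$, as in Definition~\ref{def:stable}.

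The POMDP is $\gamma$-observable if $\|O_tv\|_1\ge\gamma\|v\|_1$ for all $t$ and $v$. In that case $k\le d$, $O_t^+O_t=I$, and
\begin{equation}\label{eq:pinv}
\|O_t^+y\|_1\le\|O_tO_t^+y\|_1/\gamma\le B\|y\|,\qquad\text{where }B=\sqrt d/\gamma .
\end{equation}

\begin{lemma}\label{lem:stable}
In a $\gamma$-observable POMDP, the probe $Y_t=e_{o_{t+1}}$ is $dB$-stable.
\end{lemma}
\begin{proof}
We have $M_t(x)=O_{t+1}G_x\mu$, so we may take $A_{t,z}=O_{t+1}G_{t,z}O_t^+$. For nonempty $y=y_{j+1}\cdots y_t$, this gives $A_y=O_{t+1}G_yO_{j+1}^+$. The matrices $G_y$ are nonnegative and $\sum_y\pi(y\mid x)G_y$ is column-stochastic. Hence
\[
\sum_y\pi(y\mid x)\|A_y\|\le\sum_{i=1}^d\sum_y\pi(y\mid x)\|A_ye_i\|_1\le\sum_{i=1}^d\|O_{j+1}^+e_i\|_1\le dB.\qedhere
\]
\end{proof}

\begin{lemma}[Filter Stability, cf.~\cite{GMR23}]\label{lem:filter}
Consider $L$ consecutive steps of a $\gamma$-observable POMDP and a policy $\pi$ for these steps. Let $\alpha,\beta$ be state distributions with $\alpha\le K\beta$ entrywise. For $w\in\Sigma^L$, put $\alpha_w=\pi(w)G_w\alpha$ and $\beta_w=\pi(w)G_w\beta$. Then
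\[
\sum_{w:\,\beta_w\ne0}\Big\|\alpha_w-\|\alpha_w\|_1\frac{\beta_w}{\|\beta_w\|_1}\Big\|_1\le2\sqrt K\,e^{-\gamma^4L/32}.
\]
\end{lemma}
\begin{proof}
For $v\in\R^k$ and $\beta\ge0$, define
\[
\mathrm{dist}(v,\beta)=\min_{c\in\R}\|v-c\beta\|_1,\qquad\Psi(v,\beta)=\big(\|\beta\|_1\,\mathrm{dist}(v,\beta)\big)^{1/2}.
\]
We claim that one observation contracts $\Psi$. That is, dropping the time index,
\begin{equation}\label{eq:contract}
\sum_o\Psi(D_ov,D_o\beta)\le(1-\gamma^4/32)\,\Psi(v,\beta).
\end{equation}
If $\Psi(v,\beta)=0$, both sides vanish. Otherwise, subtracting a multiple of $\beta$ from $v$ changes neither side, and both sides scale in the same way in each argument. So we may assume that $\|v\|_1=\mathrm{dist}(v,\beta)=\|\beta\|_1=1$.

Suppose first that $\|\,|v|-\beta\|_1\ge\gamma/2$. Then the distributions $O|v|$ and $O\beta$ are at total variation distance at least $\gamma^2/4$. The left side of~\eqref{eq:contract} is at most their Hellinger affinity $\sum_o\sqrt{(O\beta)_o(O|v|)_o}$, which is at most $\sqrt{1-\gamma^4/16}\le1-\gamma^4/32$.

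Otherwise, let $v'$ have the absolute values of $\beta$ and the signs of $v$, so that $\|v-v'\|_1<\gamma/2$. Choosing $c\in\{\pm1\}$ to be the sign of $(Ov')_o$ gives $\|D_ov'-cD_o\beta\|_1=(O\beta)_o-|(Ov')_o|$. Therefore
\[
\sum_o\mathrm{dist}(D_ov,D_o\beta)\le\gamma/2+1-\|Ov'\|_1\le1-\gamma/2 .
\]
By Cauchy--Schwarz, the left side of~\eqref{eq:contract} is at most $\sqrt{1-\gamma/2}\le1-\gamma^4/32$. This proves~\eqref{eq:contract}.

Applying a stochastic matrix to both arguments does not increase $\Psi$, and $\Psi(cv,c\beta)=c\Psi(v,\beta)$ for $c\ge0$. Since $\Psi(\alpha,\beta)\le1$, induction gives $\sum_w\Psi(\alpha_w,\beta_w)\le e^{-\gamma^4L/32}$. For every $c$ we have $\big|c\|\beta_w\|_1-\|\alpha_w\|_1\big|\le\|\alpha_w-c\beta_w\|_1$, so the term for $w$ in the lemma is at most $2\,\mathrm{dist}(\alpha_w,\beta_w)$. Finally, $\mathrm{dist}(\alpha_w,\beta_w)\le\|\alpha_w\|_1\le K\|\beta_w\|_1$, which implies $\mathrm{dist}(\alpha_w,\beta_w)\le\sqrt K\,\Psi(\alpha_w,\beta_w)$.
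\end{proof}

\subsection{Learning Observable Hidden Markov Models}

\paragraph{Problem Setup}
Here $b=1$, and we identify $\Sigma$ with $[d]$.

\begin{definition}[Multi-step Observability]\label{def:multi}
Let $O_t^{(m)}\in\R^{d^m\times k}$ be the matrix whose column $s$ is the law of $(o_t,\dots,o_{t+m-1})$ given $S_t=s$. An HMM of length $H$ is \emph{$(m,\gamma)$-observable} if $\|O^{(m)}_tv\|_1\ge\gamma\|v\|_1$ for all $t\le H-m$ and all $v\in\R^k$.
\end{definition}

\begin{theorem}[Learning Algorithm for Observable HMMs]\label{thm:hmm}
Let $P$ be the law of the observations of an $(m,\gamma)$-observable HMM of length $H$. There is an algorithm that, given $m,\gamma,\eps,\tau$ and i.i.d.\ samples from $P$, runs in time $\poly(d^m,H,1/\gamma,1/\eps,\log(1/\tau))$ and outputs a distribution $Q$ with $\dtv(P,Q)\le\eps$ with probability at least $1-\tau$. The next-symbol laws of $Q$ are computable in polynomial time.
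\end{theorem}

\begin{proof}
Let $D=d+d^m$. Let $Y_t$ be the indicator vector of $o_{t+1}$, followed by the indicator vector of the window $(o_{t+1},\dots,o_{t+m})$. A window that runs past $H$ is padded with a fixed symbol. One sample from $P$ simulates one episode. By Proposition~\ref{prop:main}, it suffices to show that this probe is $(2D^{3/2}/\gamma)$-stable.

For $c:\Sigma^t\to\R$, put $v_c=\sum_xc(x)M_t(x)$. Let $P_c(y)=\sum_xc(x)P(xy)$, a signed measure on $\Sigma^{H-t}$. The second block of $v_c$ is the marginal of $P_c$ on the window. We claim that
\begin{equation}\label{eq:predictive}
\|P_c\|_1\le\|v_c\|_1/\gamma .
\end{equation}
If $H-t\le m$, the window is the whole future and this is immediate. Otherwise, let $\nu=\sum_xc(x)G_x\mu$. The second block of $v_c$ is then $O^{(m)}_{t+1}\nu$, and $\|P_c\|_1\le\|\nu\|_1\le\|O^{(m)}_{t+1}\nu\|_1/\gamma$.

Let $V_t$ be the span of the vectors $M_t(x)$. Define $A_{t+1,z}$ to be zero on $V_t^\perp$, and on $V_t$ put
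\[
A_{t+1,z}v_c=\sum_xc(x)M_{t+1}(xz).
\]
The right side is a linear function of $P_c$, so it is well defined by~\eqref{eq:predictive}. This gives the first condition of Definition~\ref{def:stable}. For nonempty $y$ of length $l$, it also gives $A_yv_c=\sum_xc(x)M_{t+l}(xy)$. Since $\|Y_{t+l}\|_1=2$,
\[
\sum_{y\in\Sigma^l}\|A_yv_c\|_1\le2\|P_c\|_1\le2\sqrt D\,\|v_c\|/\gamma .
\]
Summing over an orthonormal basis of $V_t$ yields $\sum_y\|A_y\|\le2D^{3/2}/\gamma$.
\end{proof}

\begin{remark}
The proof uses only~\eqref{eq:predictive}. So the theorem holds for every distribution in which the next $m$ symbols determine the future in this stable sense, whether or not it comes from an HMM with identifiable states.
\end{remark}

\subsection{Learning Observable POMDPs}

\paragraph{Problem Setup}
In each episode, the learner runs a policy of its choice from the initial state and sees only the observations. The value of a policy is $\E[\sum_tr_t(o_t,a_t)]$, where the rewards $r_t$ take values in $[0,1]$. We compete with all history-dependent policies.

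\begin{theorem}[Learning Algorithm for Observable POMDPs]\label{thm:pomdp}
Let $P$ be a $\gamma$-observable POMDP of horizon $H$. There is an algorithm that, given $\gamma,\eps,\tau$, uses $\poly(d,b,H,1/\gamma,1/\eps,\log(1/\tau))$ episodes and outputs a process $\wh Q$ such that, with probability at least $1-\tau$,
\[
\dtv(P^\pi,\wh Q^\pi)\le\eps\qquad\text{for every policy }\pi .
\]
Given any rewards, a $2H\eps$-optimal policy for $P$ can then be computed from $\wh Q$. Both steps take time $(db)^{O(\gamma^{-4}\log(dH/(\gamma\eps)))}\cdot\poly(\log(1/\tau))$.
\end{theorem}

Theorem~\ref{thm:pomdp-inf} follows by rescaling $\eps$.

\paragraph{Parameters}
Choose $\phi\in(0,1/2)$ such that
\begin{equation}\label{eq:phi}
9\sqrt J\,Bd^3H^2\phi\le\eps,\qquad\text{where }J=N(d,\phi^2).
\end{equation}
Since $J=O(d\log(d/\phi))$, we can take $1/\phi=\poly(d,H,1/\gamma,1/\eps)$. Put
\[
K=\frac{1+(dH+1)HJ}{\phi},\qquad L=\Big\lceil32\gamma^{-4}\ln\frac{4\sqrt K}{\phi}\Big\rceil,\qquad\delta=\frac{\phi}{8K}.
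\]
For a history of length $t-1$, let $w_t=x_h\cdots x_{t-1}$ be its \emph{window}, where $h=\max\{1,t-L\}$.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Algorithm} \texttt{Learn-POMDP}

\smallskip
Let the list $\Pi$ contain one fixed policy. Run the following for $dH+1$ rounds, and return the last $\wh Q$.
\begin{enumerate}
\item For each $h\in[H]$, let $\mu_h$ be the law of $S_h$ under a uniformly random member of $\Pi$. Apply Proposition~\ref{prop:main}, with error $\delta$, to the POMDP that starts at step $h$ from $\mu_h$ and has horizon $\min\{L+1,H-h+1\}$. Call the result $Q^{(h)}$.
\item Let $\wh Q$ be the process whose $t$th observation has law $y_t(w_t)=Q^{(\max\{1,t-L\})}(\cdot\mid w_t)$.
\item For each $t\in[H]$, set $C=\phi^2I$. While there are a policy $\pi$ and an index $i\in[d]$ with
\[
\E_{\wh Q^\pi}\big|\langle e_i,C^{-1/2}y_t(w_t)\rangle\big|>1,
\]
let $g(w_t)$ be the sign of this inner product and $f=\E_{\wh Q^\pi}[g(w_t)y_t(w_t)]$. Add $ff^\top$ to $C$, and add $\pi$ to $\Pi$.
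\end{enumerate}}}
\medskip

\paragraph{Proof of Theorem~\ref{thm:pomdp}}
An episode in Step 1 is simulated by following a random member of $\Pi$ for $h-1$ steps and discarding that part of the history. By Lemma~\ref{lem:stable}, each call uses polynomially many episodes and $(db)^{L+1}$ times polynomial time. We give each call failure probability $\tau/(H(dH+1))$, and assume that all calls succeed.

Under $\wh Q$, the windows form a fully observed Markov decision process with at most $(db)^L$ states per step. Dynamic programming therefore maximizes, over all policies, the expectations in Step 3 and the value for any rewards. This uses no episodes. Each update in Step 3 has $f^\top C^{-1}f>1$, so by Fact~\ref{fact:potential} there are at most $J$ updates for each $t$. Hence $|\Pi|\le K\phi$ throughout, and the stated complexity follows.

Fix a round. Call a pair $(t,s)$ \emph{known} if some policy that is in $\Pi$ at the start of the round has $\Pr[S_t=s]\ge\phi$. Then $\mu_t(s)\ge1/K$ for every known pair. Let $\leak(\pi)$ be the probability that $\pi$ visits an unknown pair in $P$.

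Fix a policy $\pi$. Let $\mathcal E_t$ be the event that $(j,S_j)$ is known for all $j\le t-L$. For $x\in\Sigma^{t-1}$, define
\[
\alpha_t(x)_s=\Pr_\pi[X_{<t}=x,\ \mathcal E_t,\ S_t=s],\qquad Z_t(x)=\Pr_\pi[X_{<t}=x,\ \mathcal E_t].
\]
We define $Z_t$ also for $t=H+1$, and we write $y_t(x)$ for the value of $y_t$ on the window of $x$.

\begin{claim}\label{clm:step}
For $t\le H$, we have $\sum_x\|O_t\alpha_t(x)-Z_t(x)y_t(x)\|_1\le\phi$.
\end{claim}
\begin{proof}
Let $h=\max\{1,t-L\}$. Condition on $X_{<h}$ and on $\mathcal E_t$, which depends only on the states up to time $h$. It suffices to prove the bound under this conditioning. Let $\alpha$ be the conditional law of $S_h$, and let $\beta=\mu_h$. Define $\alpha_w$ and $\beta_w$ as in Lemma~\ref{lem:filter}, for windows $w\in\Sigma^{t-h}$ and the continuation of $\pi$. Put $\bar\beta_w=\beta_w/\|\beta_w\|_1$.

If $t\le L$, then $\alpha=\beta$. If $t>L$, then $\alpha$ is supported on known states, so $\alpha\le K\beta$. In both cases $\alpha_w\le K\beta_w$, and
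\[
\sum_w\big\|O_t\alpha_w-\|\alpha_w\|_1y_t(w)\big\|_1\le\sum_w\big\|\alpha_w-\|\alpha_w\|_1\bar\beta_w\big\|_1+K\sum_w\|\beta_w\|_1\,\|O_t\bar\beta_w-y_t(w)\|_1 ,
\]
where windows with $\beta_w=0$ are omitted. The first sum on the right is zero if $t\le L$, and otherwise it is at most $\phi/2$ by Lemma~\ref{lem:filter}. In the process learned by $Q^{(h)}$, the window $w$ has probability $\|\beta_w\|_1$, and the next observation has law $O_t\bar\beta_w$. So the second sum is at most the $\ell_1$ error of $Q^{(h)}$ on the pair $(w,o_t)$ plus its $\ell_1$ error on $w$. This is at most $4\delta$, and $4K\delta=\phi/2$.
\end{proof}

The next claim says that the model dominates the part of the process that has stayed among known pairs. This holds however much of the process has left them.

\begin{claim}\label{clm:dominate}
For $t\le H+1$, we have $\sum_x\big(Z_t(x)-\wh Q^\pi(x)\big)_+\le(t-1)\phi$. Consequently,
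\begin{equation}\label{eq:sim}
\dtv(P^\pi,\wh Q^\pi)\le\leak(\pi)+H\phi .
\end{equation}
\end{claim}
\begin{proof}
The case $t=1$ is trivial. Since $\mathcal E_{t+1}\subseteq\mathcal E_t$, for $z=(o,a)$ we have
\[
Z_{t+1}(xz)\le\pi(a\mid x,o)\,(O_t\alpha_t(x))_o,\qquad\wh Q^\pi(xz)=\pi(a\mid x,o)\,\wh Q^\pi(x)\,y_t(x)_o .
\]
By Claim~\ref{clm:step}, the sum in the statement grows by at most $\phi$ from $t$ to $t+1$. For~\eqref{eq:sim}, note that $P^\pi-Z_{H+1}$ is nonnegative and has total mass at most $\leak(\pi)$.
\end{proof}

\begin{claim}\label{clm:progress}
If the policies added in a round make no new pair known, then every policy $\pi$ has $\leak(\pi)\le8\sqrt J\,Bd^3H^2\phi$.
\end{claim}
\begin{proof}
Fix an unknown pair $(t,s)$, and let $\xi$ be row $s$ of $O_t^+$. Then $\langle\xi,O_tv\rangle=v_s$ for all $v$, and $\|\xi\|\le B$ by~\eqref{eq:pinv}. Let $C=\phi^2I+\sum_lf_lf_l^\top$ be the final matrix for this $t$ in Step 3, where $f_l$ comes from the policy $\pi_l$ and the sign function $g_l$.

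We first show that $C$ is small in the direction $\xi$. There are at most $dH$ pairs, and $\pi_l$ visits each unknown one with probability less than $\phi$. So $\leak(\pi_l)\le dH\phi$. The random variable $g_l(w_t)\xi_{o_t}$ is bounded by $B$. Its mean under $\wh Q^{\pi_l}$ is $\langle\xi,f_l\rangle$. Its mean under $P^{\pi_l}$ is $\E[g_l(w_t)\mathbf 1\{S_t=s\}]$, which is at most $\phi$ in absolute value. By~\eqref{eq:sim},
\[
|\langle\xi,f_l\rangle|\le\phi+2B(dH\phi+H\phi)\le6BdH\phi .
\]
Hence $\xi^\top C\xi\le\phi^2B^2+36J(BdH\phi)^2\le49J(BdH\phi)^2$.

Now let $\pi$ be any policy. The stopping condition of Step 3 gives
\[
\E_{\wh Q^\pi}|\langle\xi,y_t\rangle|\le\|C^{1/2}\xi\|\;\E_{\wh Q^\pi}\|C^{-1/2}y_t\|_1\le7\sqrt J\,Bd^2H\phi .
\]
If $(t,s)$ is the first unknown pair visited, then $\mathcal E_t$ holds, because $L\ge1$. By Claims~\ref{clm:step} and~\ref{clm:dominate}, the probability of this event is at most
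\[
\sum_x\langle\xi,O_t\alpha_t(x)\rangle\le B\phi+\sum_xZ_t(x)|\langle\xi,y_t(x)\rangle|\le BH\phi+\E_{\wh Q^\pi}|\langle\xi,y_t\rangle|\le8\sqrt J\,Bd^2H\phi .
\]
Summing over the at most $dH$ unknown pairs proves the claim.
\end{proof}

The set of known pairs only grows, and it has size at most $dH$. So one of the $dH+1$ rounds makes no new pair known. The bound of Claim~\ref{clm:progress} holds in that round. It also holds in the last round, since $\leak(\pi)$ cannot increase. By~\eqref{eq:sim} and~\eqref{eq:phi}, the last model satisfies $\dtv(P^\pi,\wh Q^\pi)\le\eps$ for every $\pi$. The values of any policy in $P$ and in $\wh Q$ then differ by at most $H\eps$, so an optimal policy for $\wh Q$ is $2H\eps$-optimal for $P$. \qed

\section{Conclusions}

We have shown that implicit moment estimation can be carried out at polynomially large order whenever the moment tensors obey a stable linear recursion. As a result, observability alone suffices to learn HMMs in polynomial time, and to learn POMDPs from polynomially many episodes in quasi-polynomial time.

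Several questions remain. Our polynomials have large degree, and we have made no attempt to reduce it. Can observable HMMs be learned \emph{properly} in polynomial time? Does Theorem~\ref{thm:pomdp} extend to multi-step observability? Finally, is there an analogue for hidden Markov trees, where the recursion is multilinear and~\eqref{eq:rho} is no longer a least-squares problem?

\end{document}
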